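# Borel subalgebras of quantum groups and a dichotomy for coideal subalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Borel subalgebras of $U_q(\mathfrak g)$ for every semisimple $\mathfrak g$ and every $q$ that is not a root of unity. They are the stabilizers of the points of the quantum flag variety, and each has an explicit triangular decomposition. This answers a question of Heckenberger and proves conjectures of Lentner and Vocke. The proof rests on a structure theorem for all right coideal subalgebras whose Cartan part is a Hopf algebra: each one lies in a proper quantum parabolic subalgebra or is of quantum symmetric pair type.

## 1. Introduction

### 1.1 Setting

Let $\Bbbk$ be algebraically closed of characteristic $0$, and let $q\in\Bbbk^\times$ not be a root of unity. Let $U=U_q(\mathfrak g)$, in the conventions of [J]. We write $\alpha_i$ ($i\in I$) for the simple roots, $\varpi_i$ for the fundamental weights, $\rho=\sum\varpi_i$, and $Q\subset P$ for the root and weight lattices. The Weyl group is $W$, with longest element $w_0$. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $G_i=E_iK_i^{-1}$, so that
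$$\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad \Delta G_i=G_i\otimes K_i^{-1}+1\otimes G_i .$$

The $F_i$ generate $U^-$, the $G_i$ generate $G^+$, and $U^0=\Bbbk[Q]$. Put $U^{\le0}=U^-U^0$ and $U^{\ge0}=G^+U^0$. For $Y\subset I$, the objects $Q_Y,U_Y^-,G_Y^+$ use only indices in $Y$, and $w_Y$ is the longest element of $W_Y$. The standard Levi and parabolic subalgebras are $U_Y=U_Y^-G_Y^+U^0$ and $\mathcal P_Y=U_Y^-U^{\ge0}$.

All $U$-modules are finite-dimensional of type 1. The simple module $V(\lambda)$ has extremal vectors $e_{w\lambda}$.

A *coideal subalgebra* is a subalgebra $C$ with $\Delta C\subset C\otimes U$. We write $C^{\le0}=C\cap U^{\le0}$ and $C^{\ge0}=C\cap U^{\ge0}$. We call $C$

- *basic* if all its finite-dimensional simple modules are one-dimensional;
- *Borel* if it is maximal among basic coideal subalgebras;
- *solvable* if it stabilizes a complete flag in every $U$-module.

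Basic implies solvable. Let $\mathcal K$ be the set of coideal subalgebras with $C\cap U^0=\Bbbk[L]$ for a subgroup $L\subset Q$. For $C\in\mathcal K$, let $\theta$ be the orthogonal involution of $\mathbb RQ$ with fixed space $\mathbb RL$.

### 1.2 Previous results

For a reduced expression $w=s_{i_1}\cdots s_{i_t}$, put $\beta_l=s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l}$ and $\Phi^+(w)=\{\beta_1,\dots,\beta_t\}$. Using Lusztig's automorphisms, define
$$F_{\beta_l}=T_{i_1}^{-1}\cdots T_{i_{l-1}}^{-1}F_{i_l},\qquad G_{\beta_l}=T_{i_1}\cdots T_{i_{l-1}}G_{i_l}.$$
These are PBW generators of algebras $U^-[w]$ and $G^+[w]$, called $U^-[w]^{op}$ and $\psi U^+[w]$ in [LV1]. We use the following theorems of Heckenberger–Schneider [HS] and Heckenberger–Kolb [HK1, HK2], and their analogues for $G^+$.

**(K1)** The $Q$-graded coideal subalgebras inside $U^-$ are the $U^-[w]$. Every coideal subalgebra containing $U^0$ has the form $U^-[w']\,G^+[w'']\,U^0$.

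**(K2)** For a character $\phi$ of $U^-[w]$, the map $y\mapsto y_\phi=(\phi\otimes\mathrm{id})\Delta y$ is an embedding of comodule algebras. Put $\Theta(\phi)=\{\beta\in\Phi^+(w):\phi(F_\beta)\ne0\}$. The members of $\mathcal K$ inside $U^{\le0}$ are the algebras $U^-[w]_\phi\,\Bbbk[L]$ with $L\perp\Theta(\phi)$.

**(K3)** The sets $\Theta(\phi)$ are exactly the sets $\Theta\subset\Phi^+(w)$ of pairwise orthogonal roots with $\ell(s_\Theta w)=\ell(w)-|\Theta|$, where $s_\Theta=\prod_{\beta\in\Theta}s_\beta$. The values $\phi(F_\beta)\in\Bbbk^\times$ for $\beta\in\Theta$ are arbitrary.

The problem of describing all of $\mathcal K$ is raised in [HK2]. Vocke [V] found normal forms for generators and treated $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$. Letzter [Le] constructed the quantum symmetric pair subalgebras and characterized them by maximality among coideal subalgebras with a prescribed classical limit. See [Ko, RV] for generalizations.

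Heckenberger asked for a classification of the Borel subalgebras. To our knowledge it was known only for $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$ [V, LV2]. Lentner and Vocke constructed one family for every $\mathfrak g$ and listed the triangular candidates for $\mathfrak{sl}_4$ [LV1]. In [LV2] they conjectured a formula for the associated graded algebra of $U^-[w]_\phi$ (Conjecture A, proved there in type $A$ and some other cases). They also conjectured the shape of those Borel subalgebras that have a triangular decomposition (Conjecture B).

### 1.3 New results

Let $\emptyset\ne J\subset I$. A *$J$-point* is a family of lines $x_\lambda\subset V(\lambda)$, for $\lambda\in\sum_{j\in J}\mathbb N\varpi_j$, such that
$$x_{\lambda+\mu}\subset x_\lambda\otimes V(\mu)$$
under the embedding $V(\lambda+\mu)\subset V(\lambda)\otimes V(\mu)$. A *point* is an $I$-point. These are the point modules of the quantum flag varieties, studied for $SL_n$ by Ohn [O]. An algebra *fixes* $x$ if it stabilizes every $x_\lambda$. Let $B_x\in\mathcal K$ be the largest coideal subalgebra fixing $x$.

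**Theorem A.**

1. Every solvable coideal subalgebra fixes a point.
2. The map $x\mapsto B_x$ is a bijection from the points onto the Borel subalgebras of $U$.
3. Points correspond bijectively to pairs $(w,\phi)$, where $w\in W$ and $\phi$ is a character of $U^-[w]$. With $\Theta=\Theta(\phi)$ and $u=s_\Theta w$,
$$B_x=U^-[w]_\phi\cdot G^+[uw_0]_\psi\cdot\Bbbk[Q\cap\Theta^\perp].$$
The character $\psi$ is determined by $\phi$ through (5.2) and (5.3) below, and $\Theta(\psi)=\Theta$.

So every Borel subalgebra is triangular, with the Weyl group data predicted by Conjecture B. There is one family $(\Bbbk^\times)^\Theta$ for each pair $(w,\Theta)$ in (K3). For example, type $G_2$ has 12 isolated Borel subalgebras, 20 one-parameter families and 2 two-parameter families.

Call $C\in\mathcal K$ a *Letzter subalgebra of $U_Y$* if there are a subset $X\subset Y$ and a diagram automorphism $\tau$ of $Y$ such that:

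- $\tau^2=1$, $\tau|_X=-w_X$, and $\theta=-w_X\tau$ on $Q_Y$;
- $C$ is generated by $\Bbbk[L]$, the $F_k,G_k$ with $k\in X$, and elements
$$B_j=F_j+c_j\,T_{w_X}(E_{\tau j})K_j^{-1}+d_jK_j^{-1},\qquad j\in Y\setminus X,\quad c_j\in\Bbbk^\times,\ d_j\in\Bbbk .$$

This is the defining form of the quantum symmetric pair subalgebras of [Le, Ko, RV]. We allow all data for which $C\cap U^0=\Bbbk[L]$.

**Theorem B.** Every $C\in\mathcal K$ satisfies at least one of the following.

1. $C$ fixes a $\{j\}$-point for some $j\in I$. In that case it lies in a proper coideal subalgebra that contains a Borel subalgebra.
2. $C$ is a Letzter subalgebra of $U$.

No assumption is made about a classical limit.

**Corollary C.** Let $\Bbbk=\mathbb C$ and $q>0$. Give $U$ its compact $*$-structure, $K_i^*=K_i$ and $F_i^*=K_i^{-1}E_i$. Then every $*$-invariant $C\in\mathcal K$ is a Letzter subalgebra of a standard Levi subalgebra $U_Y$.

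Section 7 deduces Conjecture A of [LV2] and the classification conjecture of [LV1] in all types. We do not list all coideal subalgebras of a given parabolic.

The use of right weights and maximal terms in Section 2 follows [Le, HK1, V]. Reflections of homogeneous coideal subalgebras appear in [HK2]. The $R$-matrix description of $U^-[w]$ in Lemma 5.2 goes back to De Concini–Procesi and Yakimov [Y]. Karolinsky's classification of Lagrangian subalgebras of $\mathfrak g\oplus\mathfrak g$ served as a guide but is not used.

## 2. Tools

The map $K_i\mapsto K_i$, $E_i\mapsto F_iK_i$, $F_i\mapsto K_i^{-1}E_i$ is a Hopf isomorphism $U_{q^{-1}}(\mathfrak g)\to U$. It negates weights and exchanges $F_i$ and $G_i$ up to scalars. So every statement has a *mirror* statement.

Put $\kappa_i=-q_i/(q_i-q_i^{-1})^2$. For $\bar F=F_i+tK_i^{-1}$ and $\bar G=G_i+t'K_i^{-1}$, direct calculation gives
$$\bar G\bar F-q_i^2\bar F\bar G=(1-q_i^2)\bigl(\kappa_i+(tt'-\kappa_i)K_i^{-2}\bigr).\tag{2.1}$$
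The coideal property and a comparison of heights give
$$\Delta F_{\beta_l}\in F_{\beta_l}\otimes K_{-\beta_l}+U^-[s_{i_1}\cdots s_{i_{l-1}}]\otimes U.\tag{2.2}$$

### 2.1 Derivatives

For $y\in U^-_{-\alpha}$, define $\partial_iy$ and $\delta_iy$ by
$$\Delta y=y\otimes K_{-\alpha}+\sum_i\partial_iy\otimes F_iK_{\alpha_i-\alpha}+\cdots=1\otimes y+\sum_iF_i\otimes(\delta_iy)K_i^{-1}+\cdots.$$
Define $\partial_i'$ on $G^+$ in the same way as $\partial_i$. Iterated derivatives span the duals of $U^-_{-\alpha}$ and $G^+_\beta$, by nondegeneracy of the standard pairing [J, Chapters 6 and 8].

Call $j_1\cdots j_m$ a *word of $y$* if $\partial_{j_1}\cdots\partial_{j_m}y$ is a nonzero scalar. By coassociativity, $\partial_k$ deletes a last letter $k$ from the words of $y$, and $\delta_k$ deletes a first letter $k$.

We have $U=\bigoplus U^-_{-\alpha}G^+_\beta K_\lambda$. An element $yzK_\lambda$ of such a summand has *bidegree* $(\alpha,\beta)$, *$F$-length* $\operatorname{ht}\alpha$, and *right weight* $\lambda-\alpha-\beta$. Extend the derivatives to $U$ by
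$$\partial_i(yzK_\lambda)=(\partial_iy)zK_\lambda,\qquad \partial'_i(yzK_\lambda)=q^{-(\alpha,\alpha_i)}y(\partial_i'z)K_\lambda .$$
These operators and the projections onto right weights have the form $(\mathrm{id}\otimes\eta)\Delta$ with $\eta\in U^*$. They therefore preserve every coideal subalgebra.

Let $C\in\mathcal K$. An element of $C$ is *pure* if it has a single right weight and is an eigenvector for conjugation by all $K_\gamma$ with $\gamma\in L$. Every element of $C$ is the sum of its pure components, and these lie in $C$.

**Lemma 2.1.** Let $c\in C\in\mathcal K$, and let $(\alpha,\beta)$ be maximal among the bidegrees of $c$ in the componentwise order.

1. The $(\alpha,\beta)$-component of $c$ lies in $U^-_{-\alpha}G^+_\beta\,\Bbbk[L]$.
2. If $c$ is pure, then $\alpha-\theta\beta$ is the same for all maximal bidegrees.

*Proof.* Iterated derivatives of bidegree $(\alpha,\beta)$ kill all other components and map $c$ into $C\cap U^0$. This gives (1).

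Let $(a,b)$ be the difference of two maximal bidegrees of a pure $c$. By (1) and equality of right weights, $a+b\in L$. The eigenvector condition gives $b-a\perp L$. Hence $\theta b=a$. ∎

**Lemma 2.2.** Let $C$ be a coideal subalgebra containing $b_j=F_j+e_j$ with $e_j\in U^{\ge0}$, for each $j$ in a set $S$. Choose words $\mathbf j$ whose monomials $F_{\mathbf j}$ form a basis of $U_S^-$. Suppose $f+p\in C$, where $p\in\mathcal P_S$ has $F$-length at most $m$ and $\partial_jf=0$ for all $j\in S$. Then
$$p\in U^{\ge0}+\sum_{1\le|\mathbf j|\le m}b_{\mathbf j}\,C^{\ge0}.$$
In particular, $C\cap\mathcal P_S=\bigoplus_{\mathbf j} b_{\mathbf j}C^{\ge0}$.

*Proof.* Write $p=\sum F_{\mathbf j}u_{\mathbf j}$ with $u_{\mathbf j}\in U^{\ge0}$. If $m\ge1$, the $m$-fold derivatives $\partial_j$ with $j\in S$ show that $u_{\mathbf j}\in C$ for $|\mathbf j|=m$. Subtract the corresponding $b_{\mathbf j}u_{\mathbf j}$ and use induction on $m$. ∎

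**Lemma 2.3.** Let $G_k\in C\in\mathcal K$. Let $c=\sum_{\alpha\ne0}y_\alpha K_{\gamma+\alpha}+e\in C$ be pure, with $y_\alpha\in U^-_{-\alpha}$ and $e\in U^{\ge0}$. Then $C$ contains an element
$$\sum_{\alpha\neq 0} a_\alpha(\delta_ky_\alpha)K_{\gamma+\alpha-2\alpha_k}+e',\qquad a_\alpha\in\Bbbk^\times,\quad e'\in U^{\ge0},$$
which is pure or zero. If $e\in U^0$, then $e'=0$.

*Proof.* By [J, 6.17],
$$G_ky_\alpha-q^{(\alpha,\alpha_k)}y_\alpha G_k=a\,\partial_ky_\alpha+a'(\delta_ky_\alpha)K_k^{-2}$$
with $a,a'\ne0$. Take the component of right weight $\gamma-\alpha_k$ in $G_kc-q^{-(\gamma,\alpha_k)}cG_k$. ∎

### 2.2 Initial terms and localization

For $h\in\mathbb RQ$, grade $U$ and its modules by $(h,\text{weight})$. Let $\mathrm{in}_h$ denote the top component. For a subspace $A$, let $\mathrm{in}_hA$ be the span of the top components of its elements.

Suppose an algebra $A$ contains $K=K_\gamma$ and $a=\sum a_n$, where $Ka_nK^{-1}=q^na_n$. For every polynomial $p(z)=\sum_{r\le N}p_rz^r$ we have
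$$\sum_np(q^n)\,a_nK^N=\sum_rp_rK^raK^{N-r}\in A.\tag{2.3}$$
So $a_nK^N\in A$ for large $N$. For a coideal subalgebra $A$, it follows that
$$A^\sharp=\{aK_{-\gamma}:a\in A,\ K_\gamma\in A\}$$
is an algebra. It belongs to $\mathcal K$, and it has the same image as $A$ on every $U$-module.

**Lemma 2.4.** Let $A$ be a coideal subalgebra. Then $\mathrm{in}_hA$ is a coideal subalgebra, and it is solvable if $A$ is. The algebras $A$, $\mathrm{in}_hA$ and $A^\sharp$ have the same finite Gelfand–Kirillov dimension.

*Proof.* Multiplication, the action on modules, and the operators $(\mathrm{id}\otimes\eta)\Delta$ with $\eta$ homogeneous all send top components to top components or to zero. This proves the first two assertions.

By [DK, Proposition 1.7], the exponents of the PBW monomials of $U$ have a total order for which leading exponents add under multiplication. This remains true if we compare $h$-degrees first.

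Let $d$ be the rank of the group generated by the leading exponents of $A$. Elements with independent leading exponents show that $\operatorname{GKdim}A\ge d$. For a finite-dimensional subspace $V\subset A$, the leading exponents of $V^n$ have size $O(n)$, so $\dim V^n=O(n^d)$. Thus $\operatorname{GKdim}A=d$. The group of leading exponents is the same for all three algebras. ∎

## 3. Coideal subalgebras in normal position

Consider two conditions on $C\in\mathcal K$.

- **(a)** If $F_i+tK_i^{-1}\in C$ for some $t\in\Bbbk$, then $F_i,G_i\in C$.
- **(b)** $C^{\ge0}$ is $Q$-graded.

Put $X=\{i:F_i\in C\}$ and $S=\{j:F_j+e\in C\text{ for some }e\in U^{\ge0}\}$. Under (a), equation (2.1) shows that $\theta$ fixes $Q_X$.

**Lemma 3.1.** If (a) holds, then $C^{\le0}=U_X^-\,\Bbbk[L]$.

*Proof.* Suppose some pure $c\in C^{\le0}$ is not in $U_X^-U^0$. By Lemma 2.1 it has a unique maximal bidegree $(\alpha,0)$. Then $\alpha\notin Q_X$, and we may assume that this component lies in $U^-$. Choose $c$ with $\operatorname{ht}\alpha$ minimal.

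Let $j_1\cdots j_m$ be a word of that component. Then $\partial_{j_2}\cdots\partial_{j_m}c$ is a nonzero multiple of some $F_{j_1}+tK_{j_1}^{-1}$. By (a), $j_1\in X$ and $G_{j_1}\in C$. Lemma 2.3 gives a counterexample with $\alpha-\alpha_{j_1}$ in place of $\alpha$, a contradiction.

Hence $C^{\le0}\subset U_X^-U^0$. Lemma 2.2, applied to $C^{\le0}$, finishes the proof. ∎

**Proposition 3.2.** Let $C\in\mathcal K$ satisfy (a) and (b). Then $C\subset\mathcal P_S$. If $C\subset U_S$, then $C$ is a Letzter subalgebra of $U_S$ with pure generators $B_j$, and for $i\in S$,
$$F_i\in C\iff G_i\in C\iff\theta\alpha_i=\alpha_i.\tag{3.1}$$

*Proof.* **Step 1: $C\subset\mathcal P_S$.** Write $U=\mathcal P_S\oplus N$, where $N=\bigoplus_{\alpha\notin Q_S}U^-_{-\alpha}U^{\ge0}$. All $\partial'_i$, and the $\partial_j$ with $j\in S$, preserve both summands.

Suppose $C\not\subset\mathcal P_S$. Applying these operators repeatedly, we find $f+p\in C$ with $p\in\mathcal P_S$ and $0\ne f\in N$, where $f$ is killed by all of them. In particular $f\in U^{\le0}$. Lemma 2.2 then gives a pure element
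$$c=f+e\in C,\qquad 0\ne f\in N\cap U^{\le0},\quad e\in U^{\ge0}.$$
Among all elements of this form, choose one of minimal $F$-length.

For every $l$ we have $\partial_lf=\partial_lc\in C^{\le0}=U_X^-\Bbbk[L]$. So each word of length at least two in $f$ begins with a letter $k\in X\subset S$. If such a word existed, Lemma 2.3 would contradict minimality.

Thus $f=\sum_{j\notin S}a_jF_jK_{\gamma+\alpha_j}$. By Lemma 2.1 only one $j$ occurs, and $\gamma+\alpha_j\in L$. Multiplying by $K_{-\gamma-\alpha_j}$ shows that $j\in S$, a contradiction.

From now on assume $C\subset U_S$. For $j\in S$ choose a pure $B_j=F_j+e_j\in C$ with $e_j\in U^{\ge0}$, taking $e_j=0$ for $j\in X$. By (a), $e_j\notin U^0$ for $j\notin X$.

**Step 2: $C^{\ge0}=G_X^+\,\Bbbk[L]$.** Suppose $G_j+tK_j^{-1}\in C$. Then $j\in S$, and $G_j\in C$ by (b). The element $G_jB_j-q_j^2B_jG_j$ lies in $C^{\ge0}$, and its weight zero part is a nonzero multiple of $1-K_j^{-2}$. By (b), $\theta\alpha_j=\alpha_j$.

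If $j\notin X$, then $B_j$ has maximal bidegrees $(\alpha_j,0)$ and $(0,\beta)$ with $\beta>0$. Lemma 2.1 gives $\beta=-\theta\alpha_j=-\alpha_j$, which is absurd. So $j\in X$. Hence the mirror of (a) holds, and the mirror of Lemma 3.1 gives the claim.

By Lemma 2.2, $C$ is generated by $G_X^+\Bbbk[L]$ and the $B_j$.

**Step 3: the form of $B_j$ for $j\notin X$.** Write
$$e_j=d_jK_j^{-1}+\sum_{\beta>0}z_\beta K_{\beta-\alpha_j},\qquad z_\beta\in G^+_\beta,$$
and let $z_\beta\ne0$. Purity gives $\beta+\alpha_j\perp L$. Choose $l$ with $\partial'_lz_\beta\ne0$. Since $\partial'_lB_j\in G_X^+\Bbbk[L]$, we get $\beta-\alpha_j\in L$ and $\beta-\alpha_l\in Q_X$.

Hence $\beta=-\theta\alpha_j$, so only one $\beta$ occurs. It is not in $Q_X$, because $\theta$ fixes $Q_X$. Therefore $l\notin X$ is unique, and $\partial'_kz_\beta=0$ for $k\in X$. Put $\tau j=l$ and $Z=z_\beta K_\beta\in U^+_\beta$. In the notation of [J, 6.14], $r_k(Z)=0$ for $k\in X$.

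For $k\in X$, the element $G_kB_j-q^{(\alpha_j,\alpha_k)}B_jG_k$ is a nonzero multiple of $\mathrm{ad}(E_k)(Z)K_k^{-1}K_j^{-1}$. It lies in $G_X^+\Bbbk[L]$ and has weight outside $Q_X$. So $\mathrm{ad}(E_k)Z=0$.

The space $M=\mathrm{ad}(U_X^+)E_l$ is a simple $\mathrm{ad}\,U_X$-module with highest weight vector $T_{w_X}(E_l)$ [Ko, Lemma 3.5]. We have $Z\in MU_X^+$, and $r_k(mv)=m\,r_k(v)$ for $m\in M$, $v\in U_X^+$, $k\in X$. Thus $Z\in M$, and so $Z\in\Bbbk^\times T_{w_X}(E_l)$.

Finally, the isometry $-w_X\theta$ sends $\alpha_j$ to $\alpha_{\tau j}$ for $j\in S\setminus X$, and acts on $Q_X$ as $-w_X$. So it is a diagram automorphism of $S$. It is involutive because $\theta$ commutes with $w_X$. Steps 2 and 3 also give (3.1). ∎

**Proof of Corollary C.** If $F_i+tK_i^{-1}\in C$, then taking adjoints gives $G_i+q_i^2\bar tK_i^{-1}\in C$. Since $q_i^2|t|^2\ge0>\kappa_i$, equation (2.1) gives $K_i^{-2}\in C$. Conjugating by this element shows that $F_i,G_i\in C$. So (a) holds.

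Lemma 3.1 and $C^{\ge0}=(C^{\le0})^*$ give (b). Hence $C\subset\mathcal P_S\cap\mathcal P_S^*=U_S$, and Proposition 3.2 applies. ∎

## 4. Moving into normal position

We define four *moves* $C\to C'$ on $\mathcal K$.

- **(R+)** If $F_i\in C$ and $G_i\notin C$, put $C'=T_i(C)$.
- **(R−)** If $G_i\in C$ and $F_i\notin C$, put $C'=T_i^{-1}(C)$.
- **(E+)** If $F_i+tK_i^{-1}\in C$ with $t\ne0$, and $K_i\notin C$, put $C'=(\mathrm{in}_{\alpha_i}C)^\sharp$.
- **(E−)** The mirror of (E+).

**Lemma 4.1.** For every move the following hold.

1. $C'\in\mathcal K$. If $C$ is solvable or lies in $U_Y$, then the same holds for $C'$.
2. There is an invertible operator $g$ on $U$-modules, preserving all $U_{\{i\}}$-submodules, which sends $J$-points fixed by $C'$ to $J$-points fixed by $C$.
3. Moves (R±) preserve the rank of $L$, and moves (E±) increase it.
4. $C'$ violates (3.1) at $i$.

*Proof for (R±).* The automorphism $T_i$ is conjugation by an operator $T_i$ on modules. By [Lu, 5.3.4 and 37.3.2],
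$$\Delta(T_i)=(T_i\otimes T_i)\,\Xi^{-1},\qquad \Xi=\sum_{n\ge0}a_nF_i^n\otimes E_i^n,\quad a_0=1.$$
For $c\in C$, applying the automorphism $T_i^{-1}\otimes T_i^{-1}$ to $\Delta(T_i(c))$ therefore gives $\Xi^{-1}\Delta(c)\,\Xi$. Decompose this by the weight of the second factor. As $F_i\in C$, each component is a finite sum in $C\otimes U$. So $T_i(C)$ is a coideal subalgebra, and (1) and (3) follow.

Take $g=T_i^{-1}$. If $C'$ fixes $x$, then $C$ stabilizes $gx_\lambda$, so $F_i$ kills this line. Hence
$$gx_{\lambda+\mu}\subset\Xi\,(gx_\lambda\otimes V(\mu))=gx_\lambda\otimes V(\mu).$$
This proves (2).

We have $G_i\in\Bbbk\,T_i(F_i)\subset C'$. If also $F_i\in C'$, then $K_i^{\pm2}\in C'$. This would give $T_i(G_i)=-F_iK_i^2\in C'$, contrary to $G_i\notin C$. So (4) holds.

The case (R−) is the same. One uses $\Delta(T_i^{-1})=(T_i^{-1}\otimes T_i^{-1})\,\Xi'$, where $\Xi'=(T_i\otimes T_i)(\Xi)$ has its first factors in $\Bbbk[G_i]$.

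*Proof for (E+).* Part (1) follows from Lemma 2.4. We have $L\perp\alpha_i$, since otherwise conjugation would separate $F_i$ from $K_i^{-1}$. As $K_i^{-1}\in C'$, part (3) follows.

Work in the algebra of formal sums $\sum_{n\le n_0}c_n$ with $c_n\in U$ and $K_ic_nK_i^{-1}=q^nc_n$. These sums act on all $U$-modules. Put $p=q_i^{-2}$ and
$$\mathsf e(z)=\sum_{n\ge0}\frac{z^n}{(1-p)\cdots(1-p^n)},\qquad g=\mathsf e(aF_iK_i),\qquad a=-p/t.$$
We have $\mathsf e(pz)=(1-z)\mathsf e(z)$, and $\mathsf e(A+B)=\mathsf e(A)\mathsf e(B)$ whenever $BA=pAB$. These identities give
$$gK_i^{-1}g^{-1}=K_i^{-1}+t^{-1}F_i,\qquad g^{-1}K_ig=(1-aF_iK_i)K_i,\tag{4.1}$$
$$\Delta g=(g\otimes1)\,\mathsf e(aK_i\otimes F_iK_i).\tag{4.2}$$

Let $c\in C$ and write $g^{-1}cg=\sum_{n\le n_0}c_n$. We claim that **every $c_n$ lies in $C'$**. By (4.1), the algebra $g^{-1}Cg$ contains $K_i^{-1}$. Apply (2.3) in this algebra, with a polynomial that kills exactly the finitely many degrees above $n$. If $c_n\ne0$, the result has top component a nonzero multiple of $c_nK_i^{-N}$. Conjugation by $g$ preserves top components. So $c_nK_i^{-N}\in\mathrm{in}_{\alpha_i}C$, which proves the claim.

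Consequently, if $C'$ fixes $x$, then $C$ stabilizes each $gx_\lambda$. Since $K_i$ stabilizes $x_\lambda$, equation (4.2) shows that $gx$ is a $J$-point. This proves (2).

Since $K_i\in C'$, part (4) follows once we show $F_i\notin C'$. Suppose $F_i\in C'$, and let $C_1$ be generated by $C$ and $K_i$. By (4.1) and the claim, all components of elements of $g^{-1}C_1g$ lie in $C'$. Hence $\mathrm{in}_{\alpha_i}C_1\subset C'$, and Lemma 2.4 gives $\operatorname{GKdim}C_1\le\operatorname{GKdim}C$.

On the other hand, the sum $\sum_{n\ge0}CK_i^n$ is direct. To see this, take a bidegree that is maximal in a supposed relation, and use Lemma 2.1(1) together with $L\cap\mathbb Z\alpha_i=0$. So $\operatorname{GKdim}C_1\ge\operatorname{GKdim}C+1$, a contradiction. ∎

**Lemma 4.2.** Finitely many moves take any $C\in\mathcal K$ to an algebra satisfying (a) and (b).

*Proof.* By Lemma 4.1(3), we may assume that no sequence of moves starting at $C$ contains a move (E±). Then every algebra we reach that contains $F_i+tK_i^{-1}$ also contains $F_i$, and likewise for $G_i$.

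Consider successive moves (R+) at $i_1,\dots,i_r$. We show by induction that $s_{i_r}\cdots s_{i_1}$ is reduced. Suppose it is, but $s_is_{i_r}\cdots s_{i_1}$ is not. Then $\alpha_i=s_{i_r}\cdots s_{i_{m+1}}\alpha_{i_m}$ for some $m$. By [J, 8.20], the current algebra contains $T_{i_r}\cdots T_{i_{m+1}}G_{i_m}=G_i$. So the next move cannot be at $i$.

Therefore sequences of moves (R+) terminate, and they end in an algebra satisfying (a). Likewise, sequences of moves (R−) end in an algebra satisfying the mirror of (a). Such an algebra satisfies (b), by the mirror of Lemma 3.1.

It now suffices to show that failure of (b) persists under (R−). Indeed, the algebra reached by moves (R+) must then already satisfy (b).

So let $C^{\ge0}=G^+[v]_\psi\Bbbk[L]$ with $\Theta(\psi)\ne\emptyset$, and let $G_i\in C$. Taking top components gives $G_i\in G^+[v]$. Hence $v$ has a reduced expression beginning with $s_i$. Also $\psi(G_i)=0$, since otherwise $\alpha_i\in L\cap\Theta(\psi)$.

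Let $\beta$ be the first root of this expression with $t=\psi(G_\beta)\ne0$. By the mirror of (2.2), $G_\beta+tK_{-\beta}\in C$, whereas $K_{-\beta}\notin C$. So $C'^{\,\ge0}$ contains $T_i^{-1}(G_\beta)+tK_{-s_i\beta}$ but not its weight zero part. ∎

**Proof of Theorem B.** Move $C$ to an algebra $C'$ satisfying (a) and (b), and apply Proposition 3.2 to $C'$.

If some $j\notin S$, then $C'\subset\mathcal P_S$ fixes the $\{j\}$-point formed by the highest weight lines. By Lemma 4.1(2), $C$ fixes a $\{j\}$-point. The stabilizer of this $\{j\}$-point is proper, and it contains a Borel subalgebra by Lemma 5.5 and Theorem A.

If $S=I$, then $C'$ is a Letzter subalgebra satisfying (3.1). By Lemma 4.1(4), no move was made, so $C=C'$. ∎

## 5. Points and their stabilizers

Fix a root of $q$, so that $q^{(\mu,\nu)}$ and the operators $K_\mu$ are defined for $\mu,\nu\in P$. Fix a strictly dominant $h$ such that $(h,\cdot)$ is injective on $P$. The words "lowest" and "highest" refer to $h$.

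On vectors of weights $\mu,\mu'$, the braiding of [J, Chapter 7] is
$$\check R(v\otimes v')=q^{-(\mu,\mu')}\sum_ay_av'\otimes z_av,$$
where $(y_a)$ and $(z_a)$ are dual homogeneous bases of $U^-$ and $U^+$. For $0\neq v\in V$ and $\xi\in V^*$, define operators on all modules by
$$\mathsf R^{-}(\xi,v)v'=(\mathrm{id}\otimes\xi)\check R(v\otimes v'),\qquad \mathsf R^{+}(\xi,v)v'=(\mathrm{id}\otimes\xi)\check R^{-1}(v\otimes v').$$
If $v$ has weight components $v[\mu]$, then
$$\mathsf R^-(\xi,v)=\sum_{a,\mu}\xi(z_av[\mu])\,y_aK_{-\mu}.$$
Let $\mu_-$ and $\mu_+$ be the lowest and highest weights of $v$, and put
$$\mathsf r^-(\xi,v)=\mathsf R^-(\xi,v)K_{\mu_-}\in U^{\le0},\qquad \mathsf r^+(\xi,v)=\mathsf R^+(\xi,v)K_{-\mu_+}\in U^{\ge0}.$$
These elements have counit $\xi(v)$, and each equals $1$ for a suitable $\xi$. If $v$ has weight $\mu$ and $\xi$ is supported in weight $\nu$, they lie in $U^-_{\mu-\nu}$ and $G^+_{\mu-\nu}$ respectively.

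Let $(v_b)$ be a basis of $V$. The hexagon identities read
$$\Delta\mathsf R^\pm(\xi,v)=\sum_b\mathsf R^\pm(v_b^*,v)\otimes\mathsf R^\pm(\xi,v_b),\qquad \mathsf R^\pm(\xi\otimes\xi',v\otimes v')=\mathsf R^\pm(\xi,v)\,\mathsf R^\pm(\xi',v').\tag{5.1}$$
In particular, for fixed $v$ and either sign, the $\mathsf r^\pm(\xi,v)$ span a right coideal.

**Lemma 5.1.** Let $x$ be a $J$-point, with $x_\lambda=\Bbbk v_\lambda$. Then all $\mathsf r^\pm(\xi,v_\lambda)$ lie in $B_x$. There are $w,u\in W$ such that each $v_\lambda$ has lowest weight $w\lambda$ and highest weight $u\lambda$. The operators $K_{w\lambda+u\lambda}$ fix $x$.

*Proof.* Write $x_{\lambda+\mu}=\Bbbk v_\lambda\otimes v'$. Both $\check R$ and $\check R^{-1}$ respect the submodule $V(\lambda+\mu)$, so they map this line into $x_\mu\otimes V(\lambda)$. Thus $\mathsf R^\pm(\xi,v_\lambda)v'\in x_\mu$ for all $\xi$.

Let $\pi_-(\lambda)$ and $\pi_+(\lambda)$ be the lowest and highest weights of $v_\lambda$. Choosing $\xi$ with $\mathsf r^\pm(\xi,v_\lambda)=1$ gives
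$$\Bbbk v'=K_{\pi_-(\lambda)}x_\mu=K_{-\pi_+(\lambda)}x_\mu .$$
So all $\mathsf r^\pm(\xi,v_\lambda)$, and also $K_{\pi_-(\lambda)+\pi_+(\lambda)}$, stabilize $x_\mu$. Moreover, $\pi_\pm$ are additive.

Let $\pi$ be $\pi_+$ or $\pi_-$, and put $v=v_\lambda[\pi\lambda]$. Then $v\otimes v\in V(2\lambda)$, on which $\check R$ acts by $q^{-(\lambda,\lambda)}$. The formula for $\check R$ gives $|\pi\lambda|=|\lambda|$, so $\pi\lambda\in W\lambda$.

Put $\rho_J=\sum_{j\in J}\varpi_j$ and write $\pi\rho_J=w\rho_J$. The weights $w^{-1}\pi\varpi_j\le\varpi_j$ sum to $\rho_J$. Hence $\pi\varpi_j=w\varpi_j$ for all $j\in J$. ∎

**Lemma 5.2.** The point $x^w=(\Bbbk e_{w\lambda})_\lambda$ has stabilizer $U^-[w]\,G^+[ww_0]\,U^0$. The $\mathsf r^-(\xi,e_{w\lambda})$ generate $U^-[w]$, and the $\mathsf r^+(\xi,e_{w\lambda})$ generate $G^+[ww_0]$.

*Proof.* By (K1), the stabilizer is some $U^-[w']G^+[w'']U^0$. Each root vector $F_\beta$ of $U^-[w']$ kills $e_{w\rho}$. It belongs to a quantum $\mathfrak{sl}_2$ with Cartan element $K_\beta$, so $(w\rho,\beta)\le0$. Hence $\Phi^+(w')\subset\Phi^+(w)$.

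The $\mathsf r^-(\xi,e_{w\lambda})$ generate some $U^-[w_1]\subset U^-[w']$. For $\beta\in\Phi^+(w)$ we have $(w\rho,\beta)<0$, so $U^+_\beta e_{w\rho}\ne0$. Thus $U^-[w_1]_{-\beta}\ne0$, which forces $w_1^{-1}\beta<0$. Therefore $w_1=w'=w$. The remaining claims are the mirror statements. ∎

**Proposition 5.3.** Theorem A(3) holds.

*Proof.* Let $x$ be a point, with $w,u$ as in Lemma 5.1, and put $B=B_x$. Normalize $v_\lambda[w\lambda]=e_{w\lambda}$.

*The two halves.* The algebra $\mathrm{in}_{-h}B$ fixes $x^w$. For homogeneous $\xi$, the element $\mathsf r^-(\xi,e_{w\lambda})$ is zero or is the lowest term of $\mathsf r^-(\xi,v_\lambda)\in B^{\le0}$. So (K2) and Lemma 5.2 give
$$B^{\le0}=U^-[w]_\phi\,\Bbbk[L]$$
for some $\phi$. Put $\Theta=\Theta(\phi)$.

We have $y_\phi\in y+\sum_{0\ne\gamma\in\mathbb N\Theta}U^-K_{-\gamma}$ and $\Theta\perp L$. This has the following consequence.

> **(O)** An element of $B^{\le0}\cap U^-\Bbbk[Q\cap L^\perp]$ equals $y_\phi$, where $y$ is its component in $U^-K_0$.

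The weights of $v_\lambda$ differ by vectors orthogonal to $L$, so (O) applies to $\mathsf r^-(\xi,v_\lambda)$. Applying also the counit, we obtain
$$\mathsf r^-(\xi,v_\lambda)=\mathsf r^-(\xi,e_{w\lambda})_\phi,\qquad \xi(v_\lambda)=\phi\bigl(\mathsf r^-(\xi,e_{w\lambda})\bigr).\tag{5.2}$$
Thus $(w,\phi)$ determines $x$, and the weights of $v_\lambda$ lie in $w\lambda+\mathbb N\Theta$. It follows that $L=Q\cap\Theta^\perp$.

By the mirror argument, $B^{\ge0}=G^+[uw_0]_\psi\,\Bbbk[L]$ and
$$\mathsf r^+(\xi,v_\lambda)=\mathsf r^+(\xi,v_\lambda[u\lambda])_\psi,\qquad \xi(v_\lambda)=\psi\bigl(\mathsf r^+(\xi,v_\lambda[u\lambda])\bigr).\tag{5.3}$$
Also $L=Q\cap\Theta(\psi)^\perp$, and the weights of $v_\lambda$ lie in $u\lambda-\mathbb N\Theta(\psi)$.

We know that $u\lambda-w\lambda\in\mathbb R\Theta$. For dominant $\lambda\in Q$, Lemma 5.1 gives $u\lambda+w\lambda\in L\subset\Theta^\perp$. Hence $u=s_\Theta w$.

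*Every pair occurs.* Given $(w,\phi)$, define $v_\lambda$ by the second formula in (5.2). Its lowest component is $e_{w\lambda}$. Since $e_{w(\lambda+\mu)}$ is proportional to $e_{w\lambda}\otimes e_{w\mu}$, equation (5.1) shows that $v_{\lambda+\mu}$ is proportional to $v_\lambda\otimes K_{w\lambda}v_\mu$. So we obtain a point. Its character agrees with $\phi$ on the generators given in Lemma 5.2.

*The support of $\psi$.* Let $\beta\in\Theta$. Changing the value $\phi(F_\beta)$ to $0$ gives another character, namely a limit of torus translates of $\phi$. Its vectors are obtained from the $v_\lambda$ by deleting weight components, and their highest weights are $s_\beta u\lambda$. So $s_\beta u\rho$ is a weight of $v_\rho$, and therefore $\beta\in\mathbb R_{\ge0}\Theta(\psi)$.

Both $\Theta$ and $\Theta(\psi)$ are orthogonal bases of $L^\perp$. Orthogonal vectors with nonnegative coordinates have disjoint supports. Hence $\Theta=\Theta(\psi)$.

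*Triangularity.* Choose a homogeneous basis $(y_n)$ of $U^-$ containing a basis of $U^-[w]$. Let $c=\sum y_nu_n\in B$ with $0\ne u_n\in U^{\ge0}$. Let $-\alpha$ be the lowest weight among these $y_n$, and let $\sum'$ denote the sum over the $y_n$ of that weight. The derivatives $\partial_i$ show that the corresponding $u_n$ lie in $B^{\ge0}$.

Let $\eta$ be a linear form on some $G^+_\beta$, regarded as a map $G^+U^0\to U^0$. A combination of iterated $\partial_i'$ turns $c$ into an element of $B$ with no weight lower than $-\alpha$, whose component of weight $-\alpha$ is $\sum'y_n\eta(u_n)$. This component lies in $\mathrm{in}_{-h}B\cap U^{\le0}\subset U^-[w]U^0$.

As $\eta$ is arbitrary, all these $y_n$ lie in $U^-[w]$. Subtract $\sum'(y_n)_\phi u_n$ from $c$ and use induction on $(h,\alpha)$. This gives $B=U^-[w]_\phi B^{\ge0}$. Comparing maximal bidegrees shows that the multiplication map
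$$U^-[w]_\phi\otimes G^+[uw_0]_\psi\otimes\Bbbk[L]\to B$$
is also injective. ∎

**Proposition 5.4.** For every point $x$, the algebra $B_x$ is basic. If $B_x\subset B_{x'}$ for a point $x'$, then $x=x'$.

*Proof.* We use the following case of a theorem of Goodearl and Letzter [GL, Theorem 2.3]. Let $\Bbbk[y_1][y_2;\sigma_2,D_2]\cdots[y_n;\sigma_n,D_n]$ be an iterated Ore extension. Suppose $\sigma_l(y_m)\in q^{\mathbb Z}y_m$ for $m<l$, and $\sigma_lD_l=q^{n_l}D_l\sigma_l$ with integers $n_l\ne0$. Then all its prime ideals are completely prime. Such an algebra is basic, since a matrix algebra that is a domain has size one.

The Levendorskii–Soibelman relations (see [HK1, §3.1]) say the following in both $U^-[w]$ and $G^+[w]$. If $b$ is the $l$-th root vector and $a$ is an earlier one, then $ab-q^{(\operatorname{wt}a,\beta_l)}ba$ lies in the algebra generated by the earlier root vectors. So $A_0=G^+[uw_0]_\psi$ is an Ore extension of the required kind.

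Put $b_l=(F_{\beta_l})_\phi$ and $A_l=U^-[s_{i_1}\cdots s_{i_l}]_\phi\,A_0$. Grade these spaces by $\deg(y_\phi z_\psi)=\operatorname{wt}y+\operatorname{wt}z$.

Let $\chi$ be the character of $B^{\le0}$ on $x_\lambda$. It can be read off from the highest component of $v_\lambda$, so it is the restriction of the character $F_i\mapsto0$, $K_\gamma\mapsto q^{(u\lambda,\gamma)}$ of $U^{\le0}$. Therefore
$$(\chi\otimes\mathrm{id})\Delta b_l=q^{-(u\lambda,\beta_l)}K_{-u\lambda}\,b_l\,K_{u\lambda}.$$
Since $\check R^{-1}$ commutes with the action of $b_l$, evaluation on vectors $v_\lambda\otimes v'$ gives
$$\mathsf r^+(\xi,v_\lambda)\,b_l=q^{(u\lambda,\beta_l)}\sum(b_l)_{(1)}\,\mathsf r^+\bigl(\xi\circ(b_l)_{(2)},v_\lambda\bigr).$$
Let $\xi$ be homogeneous and put $a=\mathsf r^+(\xi,v_\lambda)$. By (2.2) and (5.3), the last identity says that
$$ab_l-q^{(\deg a,\beta_l)}b_la\ \text{ lies in }A_{l-1}\text{ and has degree }\deg a-\beta_l.\tag{5.4}$$
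By the Levendorskii–Soibelman relations, (5.4) also holds for $a=b_m$ with $m<l$.

Assume inductively that $A_{l-1}$ is a graded algebra. These elements $a$ generate it, so (5.4) holds for all homogeneous $a\in A_{l-1}$. Hence $A_l=\bigoplus_nb_l^nA_{l-1}$ is a graded Ore extension of $A_{l-1}$ of the required kind, with $n_l=\pm(\beta_l,\beta_l)$.

Finally, adjoin the $K_\gamma$ for $\gamma$ in a basis of $L$, with zero derivations. The resulting algebra is basic. It has the same image as $B_x$ on every finite-dimensional $B_x$-module, because the inverse of a matrix is a polynomial in that matrix. So $B_x$ is basic.

Now let $B_x\subset B_{x'}$. Then $\Phi^+(w)\subset\Phi^+(w')$, $\Phi^+(uw_0)\subset\Phi^+(u'w_0)$ and $L\subset L'$. By (K3),
$$|\Theta'|\le|\Theta|=\ell(w)-\ell(u)\le\ell(w')-\ell(u')=|\Theta'|.$$
So $w=w'$ and $L=L'$. Then (O) gives $\phi=\phi'$. ∎

**Lemma 5.5.** Every $J$-point $x$ is the restriction of a point.

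*Proof.* In Lemma 5.1, choose $w$ minimal in $wW_{I\setminus J}$. Then $(w\rho_J,\beta)<0$ for all $\beta\in\Phi^+(w)$. The proof of Lemma 5.2 shows that the $\mathsf r^-(\xi,e_{w\rho_J})$ already generate $U^-[w]$.

Hence $B_x^{\le0}=U^-[w']_\phi\Bbbk[L]$ with $U^-[w']\supset U^-[w]$, and (5.2) follows from (O) as before. So $x$ is the restriction of the point attached to $(w,\phi|_{U^-[w]})$. ∎

## 6. The fixed point theorem

We prove the following statement by induction on $|Y|$. The case $Y=I$ is Theorem A(1).

> *Every solvable coideal subalgebra $C\subset U_Y$ fixes a point with $x_\lambda\subset U_Ye_\lambda$ for all $\lambda$.*

The case $Y=\emptyset$ is clear. Replace $C$ by $C^\sharp$. By Lemmas 4.1 and 4.2, we may assume (a) and (b). Then $C\subset\mathcal P_S$ with $S\subset Y$.

Suppose $S\ne Y$, and put $h'=-\sum_{j\notin S}\varpi_j$. The elements of $C$ act on $U_Se_\lambda$ through their components of $h'$-degree zero. These components form the solvable coideal subalgebra $\mathrm{in}_{h'}C\cap U_S$, so induction applies.

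Now suppose $S=Y$, so that $C$ is a Letzter subalgebra of $U_Y$. We have $X=\emptyset$, because $F_k$ and $G_k$ act irreducibly on the plane $U_{\{k\}}e_{\varpi_k}$.

**Step 1: $\tau=\mathrm{id}$.** Suppose $\tau j=l\ne j$. Then $K_jK_l^{-1}\in C$, and it conjugates the pure element $B_j$ to a multiple of itself by a factor other than $1$. The same holds for $B_l$. So $d_j=d_l=0$, and every character of $C$ kills $B_j$. By solvability, $B_jB_l$ is nilpotent on every $U$-module.

If $j$ and $l$ are not adjacent, the trace of $B_jB_l$ on the two-dimensional space $U_{\{j,l\}}e_{\varpi_j}$ is $c_l\ne0$. If they are adjacent, they form a diagram of type $A_2$. The traces on the three-dimensional spaces $U_{\{j,l\}}e_{\varpi_j}$ and $U_{\{j,l\}}e_{\varpi_l}$ are then
$$c_j+q_j^{-1}c_l\qquad\text{and}\qquad c_l+q_j^{-1}c_j,$$
which cannot both vanish. Either case contradicts nilpotency.

Thus $L\perp Q_Y$ and $B_j=F_j+c_jG_j+d_jK_j^{-1}$. Choose $t_j,t_j'$ with $t_j+c_jt_j'=d_j$ and $t_jt_j'=\kappa_j$. Then
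$$B_j=\bar F_j+c_j\bar G_j,\qquad \bar F_j=F_j+t_jK_j^{-1},\quad \bar G_j=G_j+t_j'K_j^{-1}.$$

**Step 2: orthogonal nodes.** Let $Y'\subset Y$ have no edges. Let $x$ be the point with $w=\prod_{j\in Y'}s_j$ and $\phi(F_j)=t_j$. Then $u=1$ and $x_\lambda\subset U_{Y'}e_\lambda$.

For $j\in Y'$, the algebra $B_x$ contains $\bar F_j$ and $G_j+\psi(G_j)K_j^{-1}$, but not $K_j^{-2}$. By (2.1), $\psi(G_j)=t_j'$. So $B_x$ contains $\Bbbk[L]$ and all $B_j$ with $j\in Y'$. It therefore suffices to show that $Y$ itself has no edges.

Taking $Y'=\{j\}$ shows that $\bar F_j$ and $\bar G_j$ are simultaneously triangular on every $U$-module. By (2.1), corresponding diagonal entries have product $\kappa_j$. The eigenvalues of $\bar F_j$ are those of $t_jK_j^{-1}$. So the eigenvalues of $B_j$ are
$$t_j\zeta^{-1}+c_jt_j'\zeta,\tag{6.1}$$
where $\zeta$ runs through the eigenvalues of $K_j$, counted with multiplicity.

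**Step 3: $Y$ has no edges.** Suppose otherwise, and choose $j,l\in Y$ with $\langle\alpha_l,\alpha_j^\vee\rangle=-1$. By the quantum Serre relation, the element
$$\Sigma=B_j^2B_l-(q_j+q_j^{-1})B_jB_lB_j+B_lB_j^2\in C$$
has $F$-length at most $2$. By Lemma 2.2, it is a linear combination of elements $B_{\mathbf j}K_\gamma$ with $|\mathbf j|\le2$ and $\gamma\in L$.

The right weight modulo $2Q_Y$ is an algebra grading of $U_Y$, and $\Sigma$ has degree $-\alpha_l$. Since $L\cap Q_Y=0$, this forces $\Sigma=aB_l$ for a scalar $a$. Every character $\chi$ of $C$ therefore satisfies
$$\chi(B_l)\bigl((2-q_j-q_j^{-1})\chi(B_j)^2-a\bigr)=0.$$
So either $\chi(B_l)=0$, or $\chi(B_j)$ takes one of at most two values.

For a $U$-module $V$, let $m(V)$ be the largest dimension of an eigenspace of $K_j$ or $K_l$. By (6.1), each eigenvalue of $B_j$ or $B_l$ has algebraic multiplicity at most $2m(V)$. Counting the one-dimensional factors of a $C$-stable flag gives
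$$\dim V\le6\,m(V).$$
But for $V=V(\rho)^{\otimes n}$ we have $m(V)/\dim V\to0$, by the central limit theorem applied to the weights. This contradiction completes the induction. ∎

**Proof of Theorem A.** Part (1) was just proved, and part (3) is Proposition 5.3. By (1), every basic coideal subalgebra lies in some $B_x$. By Proposition 5.4, the $B_x$ are basic and pairwise incomparable. So they are exactly the Borel subalgebras, which is (2). ∎

## 7. The conjectures of Lentner and Vocke

**Corollary 7.1** (Conjecture A of [LV2]). For every strictly dominant $h$ and every character $\phi$ of $U^-[w]$, with $\Theta=\Theta(\phi)$,
$$\bigl(\mathrm{in}_hU^-[w]_\phi\bigr)^\sharp=U^-[s_\Theta w]\,\Bbbk[\mathbb Z\Theta].$$

*Proof.* Call the left side $A$, and put $u=s_\Theta w$. The vectors of the point $(w,\phi)$ have top components of weight $u\lambda$, so $A$ fixes $x^u$. By Lemma 5.2, $A\subset U^-[u]\Bbbk[\mathbb Z\Theta]$.

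Also $K_{-\beta}\in A$ for $\beta\in\Theta$. By (K2), $A=U^-[u']_{\phi'}\Bbbk[\mathbb Z\Theta]$ with $U^-[u']\subset U^-[u]$. Lemma 2.4 gives $\ell(u')+|\Theta|=\ell(w)$, so $u'=u$ by (K3). The two algebras now have the same lowest terms, and one contains the other. Induction on the height shows that they are equal. ∎

**Corollary 7.2** (the classification conjecture of [LV1, §3.5]). Suppose $B_x$ has full support, meaning $\Phi^+(w)\cap\Phi^+(uw_0)=\Theta$. Then a Lusztig automorphism maps $B_x$ to a Borel subalgebra with $u=1$, that is, to a member of the family constructed in [LV1].

*Proof.* The hypothesis says that $\Phi^+(w)\setminus\Phi^+(u)=\Theta$. By (K3), $\Phi^+(u)\subset\Phi^+(w)$, and so $U^-[u]\subset B_x$.

Let $u=s_{i_1}\cdots s_{i_r}$ be reduced. A solvable algebra never contains both $F_i$ and $G_i$, so $T=T_{i_r}\cdots T_{i_1}$ is a sequence of moves (R+). Any basic coideal subalgebra containing $T(B_x)$ admits the reverse moves. Hence $T(B_x)$ is Borel, say $T(B_x)=B_{x'}$.

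The point $T^{-1}x'$ is fixed by $B_x$, so it equals $x$. Thus $x'_\lambda$ has a component of weight $\lambda$, which means $u'=1$. Then $\Phi^+(w')=\Theta'$ consists of pairwise orthogonal roots, and these are necessarily simple. ∎

The auxiliary conjecture on Weyl groups in [LV1] is not needed.

## References

- [DK] C. De Concini, V. Kac, *Representations of quantum groups at roots of 1*, Progr. Math. 92 (1990), 471–506.
- [GL] K. Goodearl, E. Letzter, *Prime factor algebras of the coordinate ring of quantum matrices*, Proc. Amer. Math. Soc. 121 (1994), 1017–1025.
- [HK1] I. Heckenberger, S. Kolb, *Right coideal subalgebras of the Borel part of a quantized enveloping algebra*, IMRN (2011); arXiv:0910.3505.
- [HK2] I. Heckenberger, S. Kolb, *Homogeneous right coideal subalgebras of quantized enveloping algebras*, Bull. London Math. Soc. 44 (2012); arXiv:1109.3986.
- [HS] I. Heckenberger, H.-J. Schneider, *Right coideal subalgebras of Nichols algebras and the Duflo order on the Weyl groupoid*, Israel J. Math. 197 (2013).
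- [J] J. C. Jantzen, *Lectures on Quantum Groups*, AMS, 1996.
- [Ko] S. Kolb, *Quantum symmetric Kac–Moody pairs*, Adv. Math. 267 (2014), 395–469.
- [Le] G. Letzter, *Coideal subalgebras and quantum symmetric pairs*, MSRI Publ. 43 (2002); arXiv:math/0103228.
- [Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.
- [LV1] S. Lentner, K. Vocke, *A family of new Borel subalgebras of quantum groups*, arXiv:1702.06223.
- [LV2] S. Lentner, K. Vocke, *On Borel subalgebras of quantum groups*, arXiv:1905.05867.
- [O] C. Ohn, *"Classical" flag varieties for quantum groups: the standard quantum SL(n,C)*, arXiv:math/0007005.
- [RV] V. Regelskis, B. Vlaar, *Quasitriangular coideal subalgebras of $U_q(\mathfrak g)$ in terms of generalized Satake diagrams*, Bull. London Math. Soc. 52 (2020).
- [V] K. Vocke, *On right coideal subalgebras of quantum groups*, arXiv:1804.10007.
- [Y] M. Yakimov, *Invariant prime ideals in quantizations of nilpotent Lie algebras*, Proc. London Math. Soc. 101 (2010).
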